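\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\k}{{\mathbf{k}}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\sub}{\subset}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\ml}{\mathrm{ml}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\F}{\mathbb{F}}

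\title{Schmidt rank of systems of forms and small complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\k$ be a field of characteristic zero. We show that an ideal of height $h$
generated by forms of degree $\le d$ over $\k$ lies in a geometrically prime
ideal generated by a regular sequence of $O_d(h)$ forms of degree $\le d$ over
$\k$. The proof rests on a criterion for regular sequences, in terms of Schmidt
rank, whose threshold does not depend on the number of forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\k[x_1,\ldots,x_n]$. The {\it Schmidt rank}, or {\it strength}, of a form
$f\in S$ is the least number $\rk^S_\k(f)$ of forms of smaller positive degree
that generate an ideal containing $f$ (see \cite{Sch}, \cite{AH}). It is used
through a dichotomy. If the rank over $\k$ is small, then the equation $f=0$ can
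be traded for a few equations of lower degree over $\k$. If the rank over an
algebraic closure $\ov\k$ is large, then the hypersurface has good geometry. The
two cases are joined by the inequality
$$\rk^S_\k(f)\le \kappa_d\cdot\rk^S_{\ov\k}(f),\qquad d=\deg f,$$
conjectured in \cite{AKZ}. Kazhdan and Polishchuk \cite{KP} bounded one rank in
terms of the other for quartics, and polynomial bounds followed in \cite{LZ2},
\cite{BDLZ}. The linear bound is now known over perfect fields of characteristic
$0$ or $>d$, by work of Baily--Lampert \cite{BL} and Chen--Ye \cite{CY1},
\cite{CY2}.

In applications one starts with a system of $r$ forms of degree $\le d$ and
applies the dichotomy repeatedly, until the system has good geometry. The
question is how many equations are left at the end. Lampert and Ziegler
\cite{LZ1}, measuring rank modulo the forms of lower degree, arrived at a regular
sequence of length polynomial in $r$. Lampert's small ideals theorem \cite{L}
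gives an $R_\eta$-sequence of length $A(r+\eta)^B$, with $A,B$ depending on $d$,
over algebraically closed and finite fields of suitable characteristic. A version
over other fields underlies the polynomial bounds in Birch's theorem \cite{LSZ}.
These arguments require every linear combination to have rank larger than the
number of forms of its degree, so one form may be replaced by more than $r$ new
ones. Optimal bounds for a single form do not remove this loss.

We prove that in characteristic zero the true growth is linear. Moreover, the
number of forms can be replaced by the height of the ideal they generate.

\medskip

\noindent
{\bf Theorem A}. {\it For every $d$ there is a constant $A(d)$ with the following
property. Let $\k$ be a field of characteristic zero, let $I\sub S$ be an ideal
of height $h$ generated by forms of positive degrees $\le d$, and let $\eta\ge1$
be an integer. Then $I$ is contained in an ideal generated by a regular sequence
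of at most $A(d)\,\eta^{d-1}h$ forms of degree $\le d$ over $\k$, whose zero
scheme is geometrically integral, has rational singularities, and has singular
locus of codimension $>\eta$.}

\medskip

The dependence on $h$ is optimal, since a proper ideal containing $I$ needs at
least $h$ generators. Taking for $I$ the ideal of partial derivatives of one form
recovers the inequality above in characteristic zero.

Theorem A comes from the following extension of Schmidt rank to systems.

\begin{definition}
A {\it system} is a finite family $\ff$ of forms of positive degrees. We denote
by $F_e$ the space of formal linear combinations of its members of degree $e$,
and we say that an element of $F_e$ lies in an ideal if the corresponding form
does. The system is {\it $(m,\delta)$-strong} if for every $e$ and every finite
set $G$ of forms of positive degrees $<e$ over $\k$,
$$\dim\{f\in F_e\ |\ f\in (F_{<e},G)\}\le \frac{|G|}{m}+\delta.$$
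It is {\it $m$-strong} if it is $(m,0)$-strong.
\end{definition}

A single form is $m$-strong exactly when $\rk^S_\k(f)\ge m$. In general, $b$
independent combinations must need at least $mb$ new generators between them, as
in Hall's marriage condition.

\medskip

\noindent
{\bf Theorem B}. {\it For every $d$ there is a constant $m(d)$ such that, over a
field of characteristic zero and for every integer $\eta\ge 1$, each
$m(d)\eta$-strong system of forms of degree $\le d$ is a regular sequence. Its
zero scheme is geometrically integral, has rational singularities, and has
singular locus of codimension $>\eta$.}

\medskip

In the criteria of \cite{AH}, \cite{KLP}, \cite{L}, the required rank grows with
the number of forms. Here it does not. The hypothesis of Theorem B also has a
geometric meaning. By Lemma \ref{polar-lem} and Theorem B, if $\ff$ is
$m(d)N^d$-strong over $\k$, then the variety of $N$-tuples of vectors on whose
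span $\ff$ vanishes has the expected dimension. This in turn forces $\ff$ to be
$N/d$-strong over $\ov\k$. Thus the comparison of $\k$ with $\ov\k$ extends to
systems, uniformly in the number of forms.

The main technical result concerns Schmidt rank on a complete intersection. Its
constants are again independent of the number of equations.

\medskip

\noindent
{\bf Theorem C}. {\it For every $d\ge2$ there are constants $m'(d)$, $C(d)$ with
the following property. Let $\uu$ be an $m'(d)$-strong system (possibly empty) of
forms of degree $<d$ over a field $\k$ of characteristic zero, with zero set $X$.

\noindent
(i) If the zero set of a subspace $U\sub S_d$ meets $X$ in codimension $h$, then
there is a set $G$ of at most $C(d)h$ forms of degree $<d$ over $\k$ such that
$U\cap(\uu,G)$ has codimension at most $C(d)h$ in $U$.

\noindent
(ii) Let $\k=\ov\k$ and $f\in S_d$. If the set of $x\in X$ at which $df(x)$ lies
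in the span of $d\uu(x)$ has codimension $c$ in $X$, then $f\in(\uu,G)$ for a set
$G$ of at most $C(d)c$ forms of degree $<d$.}

\medskip

Unlike \cite{LZ1} and \cite{L}, we do not treat positive characteristic. We also
do not produce rational points on the resulting complete intersections. In
particular, we leave open whether a number of variables linear in $r$ suffices in
Birch's theorem.

The proof is by induction on $d$. As in \cite{KLP}, we expand the equations of a
subvariety of $X$ at a general point. This gives few generators, together with
the many Taylor coefficients of $\uu$. The idea of removing the latter by
comparing several base points is taken from \cite{LZ1}, \cite{L}. In our setting
the few generators can destroy the regularity of part of $\uu$, and we control
this by minimizing a weighted number of generators. An estimate of Katz for
exponential sums then gives Theorem B over $\ov\k$.

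To descend from a finite extension $\k[t]/(\pi)$ to $\k$, we use polynomial
curves $x(t)$ of degree so small that a congruence modulo $\pi$ forces an
identity. Rational points of multilinear varieties play a related role in
\cite{BL}, \cite{CY1}. The dimension of the space of curves is estimated by
degenerating its equations to equations indexed by a graph, a technique used in
\cite{AA}, \cite{GH}. Finally, the principle of removing many equations at once,
at a cost proportional to their number, has a precedent in Maynard's work on
fractional parts \cite{Ma}.

\section{Preliminaries}

All fields have characteristic zero, except in the point count of
Sec.\ \ref{closed-sec}. We write $S=\k[V]$. A form always has a specified positive
degree, and it may be zero. Dimension and irreducibility refer to $\ov\k$, and
codimension means a difference of dimensions. We denote by $X(\ff)$ the zero set
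of $\ff$, and we put
$$\ex(\ff)=|\ff|-\codim_V X(\ff).$$
One more form lowers the dimension of a cone by at most $1$. Hence $\ex(\ff)\ge0$,
and $\ex$ does not increase on passing to a subsystem. It vanishes exactly when
$\ff$ is a regular sequence, and then $X(\ff)$ is equidimensional. For a cone $X$
and a set of forms $H$, we write $\hgt_X(H)=\codim_X(X\cap X(H))$.

\subsection{Strong systems and polarization}

A subsystem of an $m$-strong system is $m$-strong. Suppose that a subspace
$B\sub F_e$ of dimension $b$ lies in $(F_{<e},G)$. We can delete $b$ members of
degree $e$ from $\ff$, so that the remaining ones span a complement to $B$, and
add $G$. The ideal of the new system contains $\ff$. We call this {\it exchanging
$B$ for $G$}.

\begin{lemma}\label{reg-lem}
Let $m\ge1$ be an integer. Any $r$ forms of degree $\le d$ lie in the ideal of an
$m$-strong system of at most $m^{d-1}r$ forms of degree $\le d$.
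\end{lemma}

\begin{proof}
Among the systems of degree $\le d$ whose ideal contains the given forms, choose
one minimizing $\sum_{f\in\ff}m^{\deg f}$. The minimum is at most $rm^d$, which
bounds $|\ff|$. An exchange with $b>|G|/m$ would change the sum by at most
$|G|m^{e-1}-bm^e<0$. So $\ff$ is $m$-strong.
\end{proof}

For a form $f$ of degree $e$, write
$$f(\tau_1x_1+\ldots+\tau_Nx_N)=\sum_{|\alpha|=e}\tau^\alpha f_\alpha(x_1,\ldots,x_N),
\qquad x_i\in V.$$
The number of terms is $p_e=\binom{N+e-1}{e}$. It is nondecreasing in $e$, and
$p_{e-1}/p_e\le e/N$. Let $\ff^{[N]}$ be the system on $V^N$ formed by all
$f_\alpha$ with $f\in\ff$. An inclusion between the ideals of two systems gives
an inclusion between the ideals of their polarizations. We call $\ff$
{\it $N$-regular} if $\ff^{[N]}$ is a regular sequence. This property passes to
subsystems, to smaller $N$, and to field extensions.

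\begin{lemma}\label{polar-lem}
Let $\ff$ be a system of degree $\le d$.

\noindent
(i) If $\ff$ is $m$-strong, then a subsystem of $\ff^{[N]}$ that uses at most $M$
multi-indices $\alpha$ in each degree is $m/M$-strong. In particular, $\ff^{[N]}$
is $m/N^d$-strong.

\noindent
(ii) If $\ex(\ff^{[N]})\le\delta$, then $\ff$ is $(N/d,\delta)$-strong over every
extension of $\k$.
\end{lemma}

\begin{proof}
(i) For $c\in\k^N$, the substitution $x_j=c_jx$ sends $f_\alpha$ to
$\binom{e}{\alpha}c^\alpha f$. It therefore maps formal combinations of degree $e$
members of the subsystem linearly to $F_e$. Distinct monomials are linearly
independent functions of $c$, so some $M$ of these maps are jointly injective.

Let $B$ be a space of such combinations lying in the ideal generated by the
members of lower degree and a set $G$ of forms of degree $<e$. One of our maps
sends $B$ onto a subspace of $F_e$ of dimension $\ge\dim B/M$. This subspace lies
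in the ideal generated by $F_{<e}$ and the image of $G$. Hence
$\dim B/M\le |G|/m$. The last assertion follows from $p_e\le N^d$.

\noindent
(ii) Exchange $B\sub F_e$ for $G$ and polarize. The ideal of $\ff^{[N]}$ then lies
in an ideal generated by at most $|\ff^{[N]}|-p_e\dim B+p_{e-1}|G|$ forms. Thus
$p_e\dim B\le p_{e-1}|G|+\delta$.
\end{proof}

\begin{lemma}\label{fiber-lem}
Let $\mathbf a(x)$ be a system on $V_1$, and let $\mathbf b(x,y)$ be a system on
$V_1\times V_2$ whose members are homogeneous of positive degree in $y$. Assume
that $\mathbf a(x),\mathbf b(x,y_1),\ldots,\mathbf b(x,y_M)$ is a regular
sequence. If $Z\sub X(\mathbf a)$ is irreducible of codimension $c$, then
$\ex(\mathbf b(v,\cdot))\le c/M$ for general $v\in Z$.
\end{lemma}

\begin{proof}
Let $\delta$ be the general value of $\ex(\mathbf b(v,\cdot))$ on $Z$. The zero
set of the whole sequence has dimension at least
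$\dim Z+M(\dim V_2-|\mathbf b|+\delta)$. By assumption, its dimension is
$\dim X(\mathbf a)+M(\dim V_2-|\mathbf b|)$.
\end{proof}

For example, suppose that the subsystem
$\uu(x),d\uu(x)y_1,\ldots,d\uu(x)y_M$ of $\uu^{[M+1]}$ is a regular sequence. Then
at a general point $v$ of an irreducible subvariety $Z\sub X(\uu)$,
\begin{equation}\label{corank-eq}
|\uu|-\rk d\uu(v)\le \frac1M\codim_{X(\uu)}Z.
\end{equation}

\subsection{Variables of higher degree}

We will use the following result of Erman, Sam and Snowden
\cite[Thms.\ 1.2, 1.3]{ESS}. Let $\mathbf S$ be a graded ultrapower of the standard
graded polynomial ring over $\k$ in countably many variables, and let $K$ be the
corresponding ultrapower of $\k$. Then $\mathbf S$ is the polynomial ring over $K$
on any homogeneous lift of a basis of $\mathbf S_+/\mathbf S_+^2$.

\begin{lemma}\label{weight-lem}
Suppose that every $m$-strong system of degree $\le d$ in a standard graded
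polynomial ring over $\k$ is a regular sequence. Then the same holds in
$\k[T_1,\ldots,T_n]$, where the $T_i$ have arbitrary positive degrees $w_i$.
\end{lemma}

\begin{proof}
Let $\ff$ be $m$-strong in $\k[T]$, and put
$\phi_M(T_i)=\sum_{j=1}^M z_{ij}^{w_i}$. The corresponding map of affine spaces is
surjective with fibers of constant dimension, so $\ex(\phi_M(\ff))=\ex(\ff)$. It
suffices to show that $\phi_M(\ff)$ is $m$-strong for some $M$.

Suppose not. For each $M$ there are $b\le|\ff|$ independent elements of some $F_e$
whose images lie in $(\phi_M(F_{<e}),G)$, where $G$ consists of fewer than $mb$
forms of degree $<e$. These identities involve boundedly many forms of bounded
degree. Along a nonprincipal ultrafilter they give identities of the same shape
in $\mathbf S$.

A nontrivial combination of the $\phi_M(T_i)$ of a common degree $\ge2$ has
critical locus of codimension $\ge M$, hence Schmidt rank $\ge M/2$. So the
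elements $(\phi_M(T_i))_M$ are linearly independent modulo $\mathbf S_+^2$. Thus
there is a graded homomorphism $\mathbf S\to K[T]$ sending them to the $T_i$.
Applying it, we see that $\ff$ is not $m$-strong in $K[T]$. This is an existential
statement about finitely many elements of $K$, so by \L o\'s's theorem it holds
over $\k$, a contradiction.
\end{proof}

\subsection{Polynomial curves}

Let $P_a=V^{a+1}$ be the space of curves $x(t)=x_0+x_1t+\ldots+x_at^a$. For a form
$u$ on $V$, let $[u]_i$ be the coefficient of $t^i$ in $u(x(t))$. Give the
coordinates of $x_j$ the weight $j^2$. For a homogeneous ideal $\fa\sub\k[P_a]$,
let $\ini(\fa)$ be the ideal generated by the lowest weight parts of its elements.
It has the same Hilbert function as $\fa$, hence the same height.

Let $\deg u=e$ and $0\le i\le ae$, and write $i=ej+l$ with $0\le l<e$. Among
$e$-tuples of nonnegative integers with sum $i$, the sum of squares is minimal
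exactly when $e-l$ entries equal $j$ and $l$ entries equal $j+1$. This minimum
increases strictly with $i$. Put $\langle u\rangle_i=u_{(e-l,l)}(x_j,x_{j+1})$; in
particular, $\langle u\rangle_{ej}=u(x_j)$. It follows that, for any forms
$u',u'',\ldots$ of degree $e$,
\begin{equation}\label{initial-eq}
[u]_i+[u']_{i+1}+[u'']_{i+2}+\ldots\in\fa\quad\Longrightarrow\quad
\langle u\rangle_i\in\ini(\fa).
\end{equation}

\begin{lemma}\label{chain-lem}
Let $\uu$ be $6$-regular, let $X=X(\uu)$, and let $H_0,\ldots,H_a$ be sets of forms
on $V$. Let $\fa\sub\k[P_a]$ be a proper homogeneous ideal. Suppose that
$\ini(\fa)$ contains $\rho$ members of the system
$\mathbf p=(\langle u\rangle_i)_{u\in\uu,\ 0\le i\le a\deg u}$, and contains
$\phi(x_j)$ for all $j$ and all $\phi\in H_j$. Then
$$\hgt(\fa)\ge\rho+\frac14\sum_{j=0}^a\hgt_X(H_j).$$
\end{lemma}

\begin{proof}
Put $h_j=\hgt_X(H_j)$. Adding the missing members of $\mathbf p$ to $\ini(\fa)$
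raises the height by at most $|\mathbf p|-\rho$. So let $\Sigma$ be an irreducible
component of the zero set of $\mathbf p$ and all the $\phi(x_j)$. It suffices to
show that $\codim\Sigma\ge|\mathbf p|+\frac14\sum h_j$.

Let $\mathcal J$ be the set of even or the set of odd indices in $[0,a]$, chosen
so that $\sum_{j\in\mathcal J}h_j\ge\frac12\sum h_j$. Let $\Pi$ be the closure of
the projection of $\Sigma$ to $X^{\mathcal J}$. Its codimension $\gamma$ in
$X^{\mathcal J}$ is at least $\frac12\sum h_j$.

Apart from the equations $\uu(x_j)$ with $j\in\mathcal J$, the system $\mathbf p$
splits into systems $\mathbf b_i$, $i\notin\mathcal J$. The members of
$\mathbf b_i$ have positive degree in $x_i$, and otherwise involve only its
neighbors $x_{i\pm1}$. Let $\delta_i$ be the value of $\ex$ for $\mathbf b_i$,
viewed as a system in $x_i$ over a general point of $\Pi$.

The equations of $X$ for the neighbors, together with four copies of
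$\mathbf b_i$, form a subsystem of $\uu^{[6]}$. By Lemma \ref{fiber-lem}, the
projection of $\Pi$ to the neighbors of $i$ has codimension $\ge4\delta_i$. For
$i$ in a fixed residue class modulo $4$ these sets of neighbors are disjoint, so
the sum of $4\delta_i$ over the class is at most $\gamma$. At most two classes
occur, hence $\sum\delta_i\le\gamma/2$. Therefore
$\codim\Sigma\ge|\mathbf p|+\gamma-\sum\delta_i\ge|\mathbf p|+\gamma/2$.
\end{proof}

\begin{lemma}\label{subspace-lem}
Let $\uu$ be a $6$-regular system over $\k$, let $X=X(\uu)$, and let $F$ be the
formal span of a system of forms of degree $d$ over $\k$. For every nonzero
subspace $W\sub F\otimes\ov\k$ there is a nonzero $\k$-subspace $U\sub F$ with
$$\frac{\hgt_X(U)}{\dim U}\le 4d\cdot\frac{\hgt_X(W)}{\dim W}.$$
\end{lemma}

\begin{proof}
The subspace $W$ is defined over a field $E=\k[t]/(\pi)$, where $\pi$ is monic of
some degree $\ell$. Put $\mathcal W=\{w\in F[t]\ |\ w\bmod\pi\in W\}$. For $b\ge1$,
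let $U_b\sub F$ be the space of coefficients of $t^{\ell-b}$ in elements of
$\mathcal W$ of degree $\le\ell-b$. Then $U_1\supset U_2\supset\ldots$, and
$U_b=0$ for $b>\ell$. The elements of $\mathcal W$ of degree $<\ell$ form a
$\k$-space of dimension $\ell\dim W$, so $\sum_b\dim U_b=\ell\dim W$. Hence
\begin{equation}\label{dim-sum-eq}
\sum_{j\ge0}\dim U_{dj+1}\ge \ell\dim W/d.
\end{equation}

Let $\fa\sub\k[P_{\ell-1}]$ be generated by the coefficients of the remainders
modulo $\pi$ of $u(x(t))$ and $w(x(t))$, for $u\in\uu$ and $w\in\mathcal W$.
Evaluation at the roots of $\pi$ identifies the zero set of $\fa$ with the product
of the $\ell$ conjugates of $X\cap X(W)$. So $\hgt(\fa)=\ell(|\uu|+\hgt_X(W))$.

Expand $u(x(t))/\pi(t)$ and $w(x(t))/\pi(t)$ at $t=\infty$. All coefficients of
negative powers of $t$ belong to $\fa$. Applying \eqref{initial-eq} to the
coefficient of $t^{i-\ell}$ in the first series gives
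$\langle u\rangle_i\in\ini(\fa)$ for $0\le i<\ell$.

Next, let $w_0\in U_{dj+1}$. There is $w\in\mathcal W$ with
$w/\pi=w_0t^{-dj-1}+w_1t^{-dj-2}+\ldots$, where $w_i\in F$. The coefficient of
$t^{-1}$ in $w(x(t))/\pi(t)$ is $[w_0]_{dj}+[w_1]_{dj+1}+\ldots$, so
$w_0(x_j)\in\ini(\fa)$. Lemma \ref{chain-lem} with $\rho=\ell|\uu|$ now gives
$$\sum_{j\ge0}\hgt_X(U_{dj+1})\le4\ell\hgt_X(W).$$
By \eqref{dim-sum-eq}, one of the nonzero $U_{dj+1}$ has the required property.
\end{proof}

\section{Strong systems are regular sequences}

Our goal is the following assertion.

\medskip

\noindent
$(H_d)$ {\it There is an integer $m\ge1$ such that, over every field of
characteristic zero, every $m$-strong system of degree $\le d$ is a regular
sequence.}

\medskip

A strong system of linear forms is linearly independent, so $(H_1)$ holds. In
Sec.\ \ref{glue-sec}--\ref{descent-sec} we fix $d\ge2$ and assume $(H_{d-1})$, with
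constant $m_0$. All the constants $m_i$, $C_i$, $N_1$ below are positive integers
depending only on $d$. By Lemma \ref{polar-lem}(i),
\begin{equation}\label{strong-regular-eq}
\text{every $m_0N^d$-strong system of degree $<d$ is $N$-regular.}
\end{equation}

\subsection{Gluing}\label{glue-sec}

\begin{prop}\label{glue-prop}
There are $m_1$, $C_1$ with the following property. Let
$\yy=\uu\sqcup D_1\sqcup\ldots\sqcup D_{d+1}$ be an $(m_1,\delta)$-strong system of
degree $<d$, and let $G$ be a finite set of forms of degree $<d$. Then there is a
set $G'$ of at most $C_1(|G|+\delta)$ forms of degree $<d$ such that
$$S_d\cap\bigcap_{j=1}^{d+1}(\uu,D_j,G)\sub(\uu,G').$$
\end{prop}

\begin{proof}
Let $\wt S$ be obtained from $S$ by adjoining a variable $T_y$ of degree $\deg y$
for every $y\in D_1\sqcup\ldots\sqcup D_{d+1}$. Write $T^j$ for the block
$(T_y)_{y\in D_j}$. Besides its degree, a monomial of $\wt S$ has a
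{\it multidegree} $\alpha\in\mathbb Z_{\ge0}^{d+1}$, where $\alpha_j$ is the number
of its factors from $T^j$, and an {\it order} $|\alpha|$. Let $M$ be the number of
multidegrees of order $\le d$. Put $\wt y=y-T_y$ for $y\in D_j$, and $\wt y=y$ for
$y\in\uu$.

Consider pairs $(\yy',\nn)$, where $\yy'$ is a subsystem of $\yy$ and $\nn$ is a
system of multihomogeneous forms of degree $<d$ in $\wt S$. We call such a pair
{\it admissible} if the ideal $J=(\wt{\yy}',\nn)$ contains $\wt\yy$ and $G$. For
example, $(\yy,G)$ is admissible.

Set $K=4M^2m_0$ and $L=K^{d^2}$. To a form of degree $e<d$ and order $o$ assign
the weight $K^{de-o}\in[1,L]$. Lowering the degree, or raising the order while
keeping the degree, divides the weight by at least $K$. Let $\omega$ denote the
total weight of a system. We choose an admissible pair minimizing
$$\omega(\yy')+2\omega(\nn).$$
For $z\in\nn$ we put $\wt z=z$.

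\medskip

\noindent
{\bf Step 1}. {\it The system $\mathbf z=\yy'\sqcup\nn$ is $m_0$-strong in $\wt S$.}

Otherwise, there is a space $B$ of formal combinations of its members of some
degree $e$ that lies in $(\mathbf z_{<e},H)$, where $H$ consists of fewer than
$m_0\dim B$ forms of degree $<e$. Let $H'$ be the set of multihomogeneous
components of elements of $H$. The ideal $(\mathbf z_{<e},H')$ is
multihomogeneous, so it contains the projection $B_\alpha$ of $B$ to each
multidegree. Fix $\alpha$ with $b=\dim B_\alpha\ge\dim B/M$. Then
$|H'|<M^2m_0b$.

For each $\beta$ in a basis of $B_\alpha$, write
$\beta=\sum a_iz_i+\sum a'_lh_l$, where $z_i\in\mathbf z_{<e}$, $h_l\in H'$, and all
terms have degree $e$ and multidegree $\alpha$. Let $\wt\beta$ be obtained from the
formal combination $\beta$ by replacing each $z$ with $\wt z$. Then
$$\wt\beta-\sum a_i\wt z_i-\sum a'_lh_l=(\wt\beta-\beta)-\sum a_i(\wt z_i-z_i)$$
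has degree $e$, and all its terms have order $|\alpha|+1$.

Delete $b$ members of $\mathbf z$ of degree $e$ and multidegree $\alpha$, so that
the remaining ones span a complement to $B_\alpha$. Add to $\nn$ the set $H'$ and
the at most $Mb$ nonzero multihomogeneous components of the displayed forms. The
new ideal contains all the $\wt\beta$, hence contains $J$. So the new pair is
admissible. With $\omega_0=K^{de-|\alpha|}$, the minimized quantity has lost at
least $b\omega_0$ and gained less than
$(M^2m_0+M)b\cdot2\omega_0/K\le b\omega_0$. This is a contradiction.

\medskip

\noindent
{\bf Step 2}. {\it If $m_1=2dL$, then $|\nn|\le4L|G|+2dL\delta$.}

Let $\nn^0\sub S$ consist of the members of $\nn$ of order $0$. Setting all the
$T_y$ to zero gives $\yy\sub(\yy',\nn^0)$. Let $b_e$ and $n_e$ be the numbers of
members of degree $e$ in $\yy\setminus\yy'$ and in $\nn^0$, and let $Y_e$ be the
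formal span of the members of $\yy$ of degree $e$. The map
$Y_e\to S/(\yy_{<e},\nn^0_{<e})$ has rank at most $\dim Y_e-b_e+n_e$. Since $\yy$
is $(m_1,\delta)$-strong, we get
$$b_e\le n_e+|\nn|/m_1+\delta.$$
Comparing our pair with $(\yy,G)$, we find
$$2\omega(\nn)\le2L|G|+\sum_{e<d}K^{de}b_e
\le2L|G|+\omega(\nn)+dL(|\nn|/m_1+\delta).$$
As $\omega(\nn)\ge|\nn|$, the claim follows.

\medskip

\noindent
{\bf Step 3}. {\it If $f\in\wt S$ has degree $d$ and lies in $J+(T^j)$ for all $j$,
then $f\in J$.}

By Step 1, $(H_{d-1})$ and Lemma \ref{weight-lem}, the system $\mathbf z$ is a
regular sequence. The image of $J$ in $\wt S/(T^j)$ is generated by the images of
$\wt\yy'$ and by the members of $\nn$ not involving $T^j$. The lowest order parts
of these generators form a subsystem of $\mathbf z$ not involving $T^j$, so they
are a regular sequence in $\wt S/(T^j)$. Therefore the lowest order part of every
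element of this image lies in the ideal they generate. Indeed, a cancellation in
lowest order is a combination of Koszul relations, and these lift.

Let $f_*$ be the lowest order part of $f$, of order $o$. We have shown that
$f_*\in(\mathbf z)+(T^j)$ for every $j$. These ideals are multihomogeneous. A
component of $f_*$ of multidegree $\alpha$ has $|\alpha|\le d$, so $\alpha_j=0$ for
some $j$, and the component lies in $(\mathbf z)$. Thus $f_*=\sum a_iz_i$, with all
terms of degree $d$ and order $o$. The form $f-\sum a_i\wt z_i$ satisfies the same
hypothesis as $f$, and has only terms of order $>o$. After at most $d+1$ such
steps we reach zero.

\medskip

A form of degree $d$ lying in all the ideals $(\uu,D_j,G)$ satisfies the
hypothesis of Step 3, so it lies in $J$. The substitution $T_y=y$ maps $J$ into
$(\uu,G')$, where $G'$ is the image of $\nn$. Step 2 bounds $|G'|$.
\end{proof}

\subsection{Subvarieties with a dense set of rational points}

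\begin{prop}\label{Taylor-prop}
There are $N_1\ge6$ and $C_2$ with the following property. Let $\uu$ be an
$N_1$-regular system of degree $<d$ over $\k$. Let $Z\sub X(\uu)$ be an irreducible
closed subvariety of codimension $c$ whose $\k$-points are dense, with ideal
$I(Z)\sub S$. Then there is a set $G$ of at most $C_2c$ forms of degree $<d$ over
$\k$ such that:

\noindent
(i) $S_d\cap I(Z)\cap(\uu,G)$ has codimension at most $C_2c$ in $S_d\cap I(Z)$;

\noindent
(ii) if $f\in S_d\cap I(Z)$, and $df(x)$ lies in the span of $d\uu(x)$ for general
$x\in Z$, then $f\in(\uu,G)$.
\end{prop}

\begin{proof}
For a polynomial $g$ and a point $v$, let $g_v^i(x)$ be the component of degree
$i$ of $g(v+x)$. Put $D_v=(u_v^i)_{u\in\uu,\ 1\le i<\deg u}$. Set $N=dm_1$ and
$N_1=\max(N+d+1,6)$.

For $v_1,\ldots,v_{d+1}\in Z$, consider the system
$\yy=\uu\sqcup D_{v_1}\sqcup\ldots\sqcup D_{v_{d+1}}$. If we regard the $v_j$ as
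variables, then $\yy^{[N]}$ and $\uu(v_1),\ldots,\uu(v_{d+1})$ together form a
subsystem of $\uu^{[N+d+1]}$. Lemma \ref{fiber-lem}, applied to $Z^{d+1}$ with
$M=1$, gives $\ex(\yy^{[N]})\le(d+1)c$ for general $(v_j)$. By Lemma
\ref{polar-lem}(ii), the system $\yy$ is then $(m_1,(d+1)c)$-strong. Choose such
$\k$-points $v_j$, which are also smooth points of $Z$ at which the rank of $d\uu$
takes its maximal value on $Z$.

Let $v$ be one of the $v_j$. By \eqref{corank-eq}, $\rk d\uu(v)\ge|\uu|-c$. The
conormal space of $Z$ at $v$ has dimension $|\uu|+c$. So there are
$g_1,\ldots,g_s\in I(Z)$, with $s\le2c$, which together with $\uu$ generate $I(Z)$
in the completed local ring at $v$. For $f\in S_d\cap I(Z)$, express $f(v+x)$ in
terms of these generators and take the components of degree $d$ in $x$. This gives
$$f\in\bigl(\uu,\ D_v,\ ((g_l)_v^i)_{l\le s,\ 1\le i<d}\bigr)
+\sum_{l\le s}\k\cdot(g_l)^d_v.$$

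Suppose that $f$ is as in (ii). Since $d\uu$ has constant rank on $Z$ near $v$,
there are functions $\mu_u$, regular at $v$, with $df=\sum\mu_u\,du$ at the points
of $Z$ near $v$. Then $f-\sum\mu_uu$ and its differential both vanish along $Z$
near $v$, so this function lies in $I(Z)^2$ locally. Hence
$f\in(\uu)+(g_1,\ldots,g_s)^2$ in the completed local ring. In this case the terms
$(g_l)_v^d$ are not needed above.

Let $G_0$ be the set of all $(g_l)^i_{v}$ with $1\le i<d$, for all $d+1$ points
$v$. Then $|G_0|\le2d^2c$. The forms lying in all the ideals
$(\uu,D_{v_j},G_0)$ make up a subspace of codimension $\le2(d+1)c$ in
$S_d\cap I(Z)$, and this subspace contains every $f$ as in (ii). It remains to
apply Proposition \ref{glue-prop}.
\end{proof}

\begin{cor}\label{crit-cor}
Let $\k=\ov\k$, let $\uu$ be an $N_1$-regular system of degree $<d$, and let
$f\in S_d$. If the set of $x\in X(\uu)$ at which $df(x)$ lies in the span of
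$d\uu(x)$ has codimension $c$ in $X(\uu)$, then $f\in(\uu,G)$ for a set $G$ of at
most $C_2c$ forms of degree $<d$.
\end{cor}

\begin{proof}
This set is constructible, and $f$ vanishes on it by Euler's identity. Apply
Proposition \ref{Taylor-prop}(ii) to a component of its closure of maximal
dimension.
\end{proof}

\subsection{Algebraically closed fields}\label{closed-sec}

We need the following special case of a theorem of Katz \cite[Thm.\ 4]{Ka}.

\begin{theorem}\label{Katz-thm}
Let $\Phi$ be a form of degree $d\ge2$ in $n$ variables over a finite field $\F_q$
of characteristic $>d$, and let $\psi$ be a nontrivial additive character. If the
locus $d\Phi=0$ has codimension $c$ in $\mathbb A^n$, then
$$\Bigl|q^{-n}\sum_{x\in\F_q^n}\psi(\Phi(x))\Bigr|\le C(n,d)\,q^{-c/2}.$$
\end{theorem}

\begin{prop}\label{closed-prop}
There is $m_2$ such that every $m_2$-strong system $\ff$ of degree $\le d$ over an
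algebraically closed field is a regular sequence.
\end{prop}

\begin{proof}
Take $m_2=\max(m_0N_1^d,8C_2)$. Let $\uu=(u_1,\ldots,u_R)$ be the part of $\ff$ of
degree $<d$. It is $N_1$-regular by \eqref{strong-regular-eq}. Put $X=X(\uu)$,
$F=F_d$ and $r=\dim F$. We have to show that $\dim X(\ff)\le\dim X-r$.

For $f\in F$, put
$$\Crit(f)=\Bigl\{(x,\mu)\in X\times\mathbb A^R\ \Big|\
df(x)+\sum\mu_i\,du_i(x)=0\Bigr\},\qquad\sigma(f)=\dim X-\dim\Crit(f).$$
The set $\Crit(f)$ is the critical locus of $f+\sum\mu_iu_i$ on
$V\times\mathbb A^R$. It contains the origin, and it has codimension $2R+\sigma(f)$
there. Let $Y_s=\{f\in F\ |\ \sigma(f)\le s\}$, a constructible set.

\medskip

\noindent
{\bf Step 1}. {\it We have $\sigma\ge0$, and $\dim Y_s\le s/2$ for all $s\ge0$.}

Take a component of $\Crit(f)$ of maximal dimension, and let $c$ be the
codimension of its image in $X$. By \eqref{corank-eq} with $M=2$, its general
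fiber over this image has dimension $\le c/2$. Hence $\sigma(f)\ge c/2\ge0$. By
Corollary \ref{crit-cor}, every $f\in Y_s$ satisfies
$$f\equiv\sum_{j=1}^{2C_2s}a_jb_j\mod(\uu)$$
for some forms $a_j,b_j$ of degree $<d$.

For each of the finitely many choices of degrees, the solutions $(f,a,b)$ of this
congruence form a variety. The projections of these varieties to $F$ cover $Y_s$.
By generic smoothness, one of these projections has a tangent map of rank
$\ge\dim Y_s$ at some point $(f,a,b)$. A tangent vector at this point satisfies
$$\dot f\equiv\sum(\dot a_jb_j+a_j\dot b_j)\mod(\uu).$$
Thus a subspace of $F$ of dimension $\ge\dim Y_s$ lies in the ideal generated by
$\uu$ and the $4C_2s$ forms $a_j,b_j$. Since $\ff$ is $m_2$-strong,
$\dim Y_s\le4C_2s/m_2\le s/2$.

\medskip

\noindent
{\bf Step 2}. {\it Counting points.}

The system is defined over a finitely generated subring of $\k$, and dimensions
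of fibers are constructible functions. Reducing modulo a suitable maximal ideal,
we get a system over a finite field of characteristic $>d$ for which $X$, $X(\ff)$
and all the $Y_s$ have the same dimensions as before (with $Y_s$ empty for $s<0$).
Let $\F_q$ run over the extensions of this field. We claim that, uniformly in $q$
and in $f\in F(\F_q)$,
\begin{equation}\label{sum-eq}
\sum_{x\in X(\F_q)}\psi(f(x))=O\bigl(q^{\dim X-\sigma(f)/2}\bigr).
\end{equation}

Put $n=\dim V$, $M=n+R$ and $w_i=d-\deg u_i\ge1$. Note that $M\ge2R+\sigma(f)$.
Consider the form of degree $d$
$$\Phi(x,z)=f(x)+\sum_{i=1}^R\mu_i(z)u_i(x),\qquad
\mu_i(z)=\sum_{j=1}^M\prod_{l=1}^{w_i}z_{ijl}.$$
For $a\in\F_q^*$, the mean of $\psi(a\mu_i(z))$ has absolute value at most
$(d/q)^M$. So the mean of $\psi(\Phi)$ equals
$$q^{-n}\sum_{x\in X(\F_q)}\psi(f(x))+O(q^{-M}).$$
The map $(x,z)\mapsto(x,\mu(z))$ is smooth outside a set of codimension $\ge M$.
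Where it is smooth, the critical locus of $\Phi$ is the preimage of $\Crit(f)$.
Hence the critical locus of $\Phi$ has codimension $\ge2R+\sigma(f)$. As
$\dim X=n-R$, Theorem \ref{Katz-thm} gives \eqref{sum-eq}.

By Step 1, $|Y_s(\F_q)|=O(q^{s/2})$. Therefore
$$|X(\ff)(\F_q)|=q^{-r}\sum_{f\in F(\F_q)}\ \sum_{x\in X(\F_q)}\psi(f(x))
=O(q^{\dim X-r}).$$
By the Lang--Weil estimate, $\dim X(\ff)\le\dim X-r$.
\end{proof}

\subsection{Descent to the ground field}\label{descent-sec}

Put $m_3=m_0(dN_1)^d$. If $\uu$ is an $m_3$-strong system of degree $<d$, then both
$\uu$ and $\uu^{[d]}$ are $N_1$-regular, by Lemma \ref{polar-lem}(i) and
\eqref{strong-regular-eq}.

\begin{prop}\label{height-prop}
There is $C_3$ with the following property. Let $\uu$ be an $m_3$-strong system of
degree $<d$ over $\k$, and let $U\sub S_d$ be a subspace with
$\hgt_{X(\uu)}(U)=h$. Then there is a set $G$ of at most $C_3h$ forms of degree
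$<d$ over $\k$ such that $U\cap(\uu,G)$ has codimension at most $C_3h$ in $U$.
\end{prop}

\begin{proof}
Apply Proposition \ref{Taylor-prop}(i) over $\ov\k$ to a component of
$X(\uu)\cap X(U)$ of codimension $h$ in $X(\uu)$. We get $U\sub(\uu,G_0)$, where
$G_0$ consists of at most $2C_2h$ forms of degree $\le d$. This inclusion holds
over some field $E=\k[t]/(\pi)$. Let $\ell=\deg\pi$.

For a system $\mathbf g$ of degree $\le d$, let $\mathbf g^{\ml}\sub\mathbf g^{[d]}$
consist of the multilinear members $g_\alpha$, $\alpha\in\{0,1\}^d$. Put
$\ww=\uu^{\ml}$ and $X'=X(\ww)\sub V^d$. The system $\ww$ is $N_1$-regular. For
$f\in U$, the form $f^{\ml}=f_{(1,\ldots,1)}$ lies in $(\ww,G_0^{\ml})$. We will
construct a subvariety of $X'$ of small codimension, with dense $\k$-points, on
which all these forms vanish.

Let $a=\lceil\ell/d\rceil-1$, so that $da<\ell\le d(a+1)$. Let $P_a$ now be the
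space of curves $x(t)$ of degree $\le a$ in $V^d$. It is a product of $d$ blocks,
one for each factor $V$. Consider the conditions
$$w(x(t))=0\ \text{ in }\k[t]\quad(w\in\ww),\qquad
g(x(t)\bmod\pi)=0\ \text{ in }E\quad(g\in G_0^{\ml}).$$
The first group consists of $\rho=\sum_{w\in\ww}(a\deg w+1)$ equations over $\k$,
and the second of at most $\ell2^d|G_0|$. Each equation is linear in each block
that it involves.

We solve these equations one block at a time. Suppose that we have an irreducible
variety with dense $\k$-points in the first $i-1$ blocks. The equations whose last
block is the $i$th are linear in that block. Over the open set where they have
maximal rank, their solutions form a vector bundle defined over $\k$, and we take
its closure. After $d$ steps we obtain an irreducible variety
$\mathcal M\sub P_a$ of solutions, with dense $\k$-points, such that
$$\codim\mathcal M\le\rho+\ell2^d|G_0|.$$

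Let $Z\sub X'$ be the closure of the image of the map
$\mathbb A^2\times\mathcal M\to V^d$, $(\lambda,t,x)\mapsto\lambda x(t)$. It is an
irreducible cone with dense $\k$-points. For $f\in U$ and $x\in\mathcal M(\k)$, the
polynomial $f^{\ml}(x(t))$ is divisible by $\pi$ and has degree $\le da<\ell$, so it
is zero. Thus $f^{\ml}\in I(Z)$.

Let $\fa$ be the ideal generated by all $[\phi]_i$, where $\phi$ runs over the
forms in $I(Z)$. It vanishes on $\mathcal M$, so $\hgt(\fa)\le\codim\mathcal M$. By
\eqref{initial-eq}, $\ini(\fa)$ contains all $\rho$ forms $\langle w\rangle_i$, as
well as all the $\phi(x_j)$. Lemma \ref{chain-lem} gives
$$\rho+\frac{a+1}{4}\codim_{X'}Z\le\rho+\ell2^d|G_0|.$$
Hence $\codim_{X'}Z\le d2^{d+3}C_2h$.

Put $C_3=d2^{d+3}C_2^2$. By Proposition \ref{Taylor-prop}(i), applied over $\k$ to
$\ww$ and $Z$, there is a set $G_1$ of at most $C_3h$ forms of degree $<d$ on $V^d$
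such that $f^{\ml}\in(\ww,G_1)$ for all $f$ in a subspace of $U$ of codimension
$\le C_3h$. Restriction to the diagonal $V\sub V^d$ sends $f^{\ml}$ to $d!f$, and
sends $\ww$ into $(\uu)$. We take for $G$ the restriction of $G_1$.
\end{proof}

\begin{proof}[Proof of $(H_d)$]
Put $N=8d^2m_2C_3$ and $m=m_3N^d$. Let $\ff$ be an $m$-strong system of degree
$\le d$ over $\k$, and let $\uu$ be its part of degree $<d$. By Proposition
\ref{closed-prop}, it suffices to show that $\ff$ is $m_2$-strong over $\ov\k$.

The system $\uu$ is $N$-regular by \eqref{strong-regular-eq}. So it is
$m_2$-strong over $\ov\k$, by Lemma \ref{polar-lem}(ii). It remains to exclude a
nonzero subspace $W\sub F_d\otimes\ov\k$ lying in $(\uu,G)$, where $G$ is a set of
fewer than $m_2\dim W$ forms of degree $<d$ over $\ov\k$.

By Lemma \ref{polar-lem}(i), the systems $\ff^{[N]}$ and $\uu^{[N]}$ are
$m_3$-strong over $\k$. In particular, $\uu^{[N]}$ is $6$-regular. Put
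$X=X(\uu^{[N]})$, and let $F'$ be the formal span of the members of $\ff^{[N]}$ of
degree $d$. The polarizations of elements of $W$ span a subspace
$W'\sub F'\otimes\ov\k$ of dimension $p_d\dim W$, which lies in
$(\uu^{[N]},G^{[N]})$. Therefore
$$\frac{\hgt_X(W')}{\dim W'}\le\frac{p_{d-1}|G|}{p_d\dim W}\le\frac{dm_2}{N}.$$
Lemma \ref{subspace-lem} gives a nonzero $\k$-subspace $U\sub F'$ with
$$C_3\hgt_X(U)\le\frac{4d^2m_2C_3}{N}\dim U=\frac12\dim U.$$
By Proposition \ref{height-prop}, a subspace of $U$ of dimension
$\ge\frac12\dim U$ lies in $(\uu^{[N]},G')$, where $G'$ consists of at most
$\frac12\dim U$ forms of degree $<d$ over $\k$. Since $m_3>1$, this contradicts the
fact that $\ff^{[N]}$ is $m_3$-strong.
\end{proof}

\subsection{Proofs of Theorems A, B and C}

We now know $(H_d)$ for every $d$, so the results of this section hold
unconditionally. Theorem C is the combination of Proposition \ref{height-prop} and
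Corollary \ref{crit-cor}, with $m'(d)=m_3$ and $C(d)=C_3$.

\begin{proof}[Proof of Theorem B]
Let $m$ be the constant in $(H_d)$, and put $m(d)=6^dm$. Let $\ff$ be an
$m(d)\eta$-strong system of $r$ forms of degree $\le d$, with zero scheme $X$. By
Lemma \ref{polar-lem}(i) and $(H_d)$, it is $6$-regular, and in particular a
regular sequence.

The system $\ff(x),d\ff(x)y_1,\ldots,d\ff(x)y_{\eta+1}$ uses $\eta+2\le6^d\eta$
multi-indices in each degree, so it is also a regular sequence. By
\eqref{corank-eq}, the locus in $X$ where $\rk d\ff<r$ has codimension $>\eta$. Thus
$X_{\ov\k}$ is a complete intersection that is smooth in codimension $1$, hence
normal. Being a cone, it is connected, hence integral.

By a theorem of Musta\c t\u a \cite{Mu}, a local complete intersection variety over
$\ov\k$ has rational singularities if and only if all its jet schemes are
irreducible. We can assume that $X$ is singular. Its $a$th jet scheme is cut out
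in $P_a$ by the $(a+1)r$ forms $[f]_i$, where $f\in\ff$ and $0\le i\le a$. So each
of its components has codimension $\le(a+1)r$.

Add to these forms the equations $\phi(x_0)$, where $\phi$ runs over the forms
vanishing on the singular locus of $X$. By \eqref{initial-eq} and Lemma
\ref{chain-lem}, the resulting ideal has height $>(a+1)r$. Hence no component of
the jet scheme lies over the singular locus. Over the smooth locus the jet scheme
is a bundle of affine spaces, so it is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem A]
For each $e\le d$, the zero set of $I\cap S_e$ has codimension $\le h$. In
particular, $\dim(I\cap S_1)\le h$. For $e\ge2$, Theorem C(i) with $\uu$ empty shows
that $I\cap S_e$ lies in an ideal generated by at most $2C(e)h$ forms of degree
$\le e$ over $\k$. So $I$ lies in an ideal generated by at most
$\bigl(1+2\sum_{e=2}^dC(e)\bigr)h$ forms of degree $\le d$.

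By Lemma \ref{reg-lem}, these forms lie in the ideal of an $m(d)\eta$-strong
system of at most $A(d)\eta^{d-1}h$ forms of degree $\le d$, where
$$A(d)=m(d)^{d-1}\Bigl(1+2\sum_{e=2}^dC(e)\Bigr).$$
By Theorem B, this system has all the required properties.
\end{proof}

\end{document}
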